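\documentclass[12pt]{amsart}
\usepackage[margin=75pt]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cB{\mathcal{B}}
\def\cQ{\mathcal{Q}}
\def\bu{\mathbf{u}}
\def\bj{\mathbf{j}}
\def\I{\mathrm{I}}
\def\II{\mathrm{II}}
\def\covol{\operatorname{covol}}
\def\geq{\geqslant}
\def\leq{\leqslant}

\begin{document}
\title{Prime number theorem for skew products of finite smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $d\geq1$ there is a finite $r$ with the following property. If $g:\T^d\to\T^{d'}$ is of class $C^r$ and the map $T(x,y)=(x+\alpha,y+g(x))$ is uniquely ergodic, then every orbit of $T$ is equidistributed along the primes. Kanigowski, Lema\'nczyk and Radziwi{\l\l} proved this for $d=d'=1$ and real-analytic $g$ of zero mean, and asked whether it holds for $g\in C^\infty$. We also describe the prime averages when $T$ is not uniquely ergodic. On $\T^2$, for $g$ of zero mean, they are asymptotic to the Birkhoff averages at every point.
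\end{abstract}
\maketitle

\section*{Introduction}

Given a continuous map $T$ of a compact metric space $X$ and $f\in C(X)$, consider the averages over primes
\begin{equation}\label{eq:avg}
\frac1N\sum_{p\leq N}f(T^pz)\log p .
\end{equation}
Bourgain \cite{Bo} and Wierdl \cite{Wi} proved that they converge almost everywhere for each invariant measure. If they converge for all $f$ and at \emph{every} $z$, one says that $T$ satisfies a \emph{prime number theorem}. The classical examples are algebraic or symbolic, such as rotations \cite{Vi}, nilsystems \cite{GT2} and automatic sequences \cite{Mu}.

This paper concerns the skew products
$$
T=T_{\alpha,g}:\T^d\times\T^{d'}\to\T^d\times\T^{d'},\qquad T(x,y)=(x+\alpha,y+g(x)),
$$
where $\alpha\in\R^d$ and $g:\T^d\to\T^{d'}$. Kanigowski, Lema\'nczyk and Radziwi{\l\l} \cite{KLR} proved a prime number theorem for uniquely ergodic $T$ when $d=d'=1$ and $g$ is a real-valued analytic function of zero mean. They also showed that it can fail for continuous $g$. They posed the case $g\in C^\infty$ as an open question. As for finite smoothness, they remarked that it is accessible for special $\alpha$ under the Generalized Riemann Hypothesis, and left general $\alpha$ open even under that hypothesis.

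Later work has treated certain smooth flows on $\T^2$ with specially chosen frequencies \cite{Ka}, Toeplitz subshifts \cite{FKL}, and polynomial times in rigid systems \cite{Kas}. The short interval estimate used in \cite{KLR} has been strengthened \cite{MSTT,MPPTW}, and M\"obius disjointness of skew products on $\T^2$ is known in class $C^{1+\varepsilon}$ \cite{dF}. To our knowledge, however, the questions above have remained open. Our main result answers both, unconditionally and in every dimension.

\begin{theorem}\label{thm:main}
For every $d\geq1$ there is an integer $r(d)$ such that the following holds. Let $d'\geq1$, $\alpha\in\R^d$ and $g\in C^{r(d)}(\T^d,\T^{d'})$. If $T=T_{\alpha,g}$ is uniquely ergodic, then for every continuous $f:\T^{d+d'}\to\C$,
$$
\frac1N\sum_{p\leq N}f(T^pz)\log p\longrightarrow\int_{\T^{d+d'}}f\qquad(N\to\infty),
$$
uniformly in $z\in\T^{d+d'}$.
\end{theorem}

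There is no Diophantine condition on $\alpha$, and no condition on the mean or the homotopy class of $g$. We deduce Theorem \ref{thm:main} from a quantitative statement in which ergodicity plays no role. Let $c_q$ be the Ramanujan sum, and let
$$
\Lambda_w(m)=\sum_{q\leq w}\frac{\mu(q)}{\varphi(q)}c_q(m)
$$
be the periodic approximation to the von Mangoldt function used by Heath-Brown \cite{HB}.

\begin{theorem}\label{thm:quant}
For every $d\geq1$ there is $c(d)>0$ such that the following holds. Let $g\in C^{r(d)}(\T^d,\T^{d'})$, let $f$ be a trigonometric polynomial and let $A\geq1$. Then, uniformly in $\alpha$, $z$ and $1\leq w\leq(\log N)^A$,
$$
\frac1N\sum_{p\leq N}f(T^pz)\log p=\frac1N\sum_{m\leq N}\Lambda_w(m)f(T^mz)+O_{f,g,A}\big(w^{-c(d)}\big).
$$
\end{theorem}

In the setting of \cite{KLR} the weight $\Lambda_w$ can be removed.

\begin{corollary}\label{cor:main}
Let $\alpha$ be irrational and let $g\in C^{r(1)}(\T,\R)$ have zero mean. Then for every $f\in C(\T^2)$,
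$$
\sup_{z\in\T^2}\Big|\frac1N\sum_{p\leq N}f(T^pz)\log p-\frac1N\sum_{m\leq N}f(T^mz)\Big|\longrightarrow0 .
$$
In particular, if $T$ is minimal, then it satisfies a prime number theorem if and only if it is uniquely ergodic.
\end{corollary}

It is asked in \cite{KLR} whether \eqref{eq:avg} converges everywhere for all analytic skew products. By Corollary \ref{cor:main} it does not, since Furstenberg \cite{Fu} constructed an analytic example of zero mean that is minimal but not uniquely ergodic.

Let us compare the methods. The proof in \cite{KLR} approximates $T$ by periodic systems, using the continued fraction of $\alpha$, because type II sums with long variables appeared to be out of reach. We estimate those sums directly. They need not exhibit cancellation, but we isolate the part of the orbit responsible for this, up to a power saving. That part is then controlled using the fact that an orbit contains few different short words.

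Several ideas are borrowed. The reduction to an irrational rotation, and the use of the lemmas of Weyl and Vinogradov in type II sums, follow Green and Tao \cite{GT1,GT2}. The functions $m^{i\theta}$ appear as the obstruction to type II estimates in \cite{MS,MSTT}. From \cite{KLR} we take the idea of treating characters that lack a good zero-free region through character sums over the integers. Our local use of the Remez inequality is a relative of the use of Nazarov's inequality there. High moments of short sums go back to Davenport and Erd\H{o}s \cite{DE}, Burgess \cite{Bu}, and Montgomery and Vaughan \cite{MV}. Counting orbit segments is familiar from work on M\"obius disjointness \cite{HWY}.

The proof has two limitations.
\begin{enumerate}
\item The number $r(d)$ is computable but large, and we have not computed it. The optimal smoothness remains unknown, even for $d=1$.
\item The implied constant in Theorem \ref{thm:quant} is ineffective, because Siegel's theorem is used.
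\end{enumerate}

\section{Outline of the proof}

Let $f$ be a character of the torus and put $F(m)=f(T^mz)$ for $N<m\leq2N$. We use only two properties of $F$. First, it contains only $K^{O(1)}$ essentially different words of length $K$. Second, $F(m)=e(\Phi(m/N,m\alpha))$ for a function $\Phi$ with $\|\Phi\|_{C^r}\leq N^3$. We write $\Lambda=\Lambda^{\I}+\Lambda^{\II}$ by Vaughan's identity, with a cut-off $U$ equal to a small fixed power of $N$.

\subsection{Divisor sums} A combination of Ramanujan sums with large moduli, or a divisor sum twisted by a character of large conductor, rarely correlates with any given short word. A high moment makes this quantitative enough to survive a union bound over all words of $F$. This allows us to replace $\Lambda^{\I}$ by $\Lambda_w$.

\subsection{Type II sums} On cubes of side $N^{-O(1/r)}$ the function $\Phi$ is close to a polynomial. Its degree is about $r$, which is too large for a direct use of Weyl's inequality. We look instead at its derivatives of an order $k$ that does not depend on $r$. If the type II sum of a cube is large, these derivatives must be small, once a multiple of $\log m$ has been subtracted. What is left is a polynomial of degree less than $k$, and we show that it is rational up to a slowly varying term. All losses are powers of the number of cubes, with exponents independent of $r$. This is why a finite $r$ suffices. As a result, in type II sums $F$ can be replaced by a \emph{model}: a sum of $N^\varepsilon$ periodic functions, multiplied by smooth weights and by functions $m^{i\theta}$.

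\subsection{The model along primes} We expand the model into the functions $\chi(m)m^{i\theta}$. For small conductors the known zero-free region suffices. For large conductors we recover the coefficient of $\chi(m)m^{i\theta}$ with a test function that is both a type II sum and a short divisor sum. The first feature lets us return from the model to $F$. The second then shows that the coefficient is small.

\subsection*{Plan of the paper} Part 1 establishes the two properties of $F$ (Section \ref{sec:coc}) and the estimate for divisor sums (Section \ref{sec:words}). In Part 2, Section \ref{sec:lem} collects auxiliary results, Section \ref{sec:II} constructs the model, Section \ref{sec:model} bounds the contribution of $\Lambda^{\II}$, and Section \ref{sec:proof} proves the results stated above.

\subsection*{Notation} We write $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance to $\Z$, and $\tau$ for the divisor function. The \emph{height} of a polynomial is the largest modulus of its coefficients. The mean value of a periodic function $G$ on $\Z$ is $\E G$. The constant function $1$ counts as a primitive character. Throughout, $N$ is a large real number and
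$$
L=\log N,\qquad D=2d+30,\qquad \ell=2D,\qquad\delta=\frac1{100\ell},\qquad U=N^\delta .
$$
We put $\langle F,G\rangle=N^{-1}\sum_{N<m\leq2N}F(m)G(m)$, without complex conjugation. Implied constants may depend on $d$, $f$, $g$ and other fixed parameters, but never on $N$, $\alpha$ or $z$. A quantity is \emph{negligible} if it is $O_A(L^{-A})$ for every $A$.

\part{Orbits weighted by divisor sums}

\section{Properties of smooth cocycles}\label{sec:coc}

In this section $f(x,y)=e(\xi\cdot x+\xi'\cdot y)$ is a character, $z=(x_0,y_0)$ and $F(m)=f(T^mz)$.

\begin{definition}
A function $G$ that is $O(1)$ on $[N,3N]$ has \emph{complexity at most $D'$} if for every integer $1\leq K\leq N^{1/7}$ there is a set $\mathcal W_K$ of $O(K^{D'})$ vectors in $\C^K$, with entries $O(1)$, that has the following property. For each integer $m\in[N,2N]$ there are $\omega\in\mathcal W_K$ and $\zeta=O(1)$ with
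$$
G(m+k)=\zeta\omega_k+O(1/K)\qquad(1\leq k\leq K).
$$
\end{definition}

The complexity of a product is at most the sum of the complexities.

\begin{lemma}\label{lem:compl}
If $g$ is Lipschitz, then $F$ has complexity at most $2d$. The functions $\log(m/N)$ and $(m/N)^{-1-i\theta}$, $|\theta|\leq N^5$, have complexity at most $30$.
\end{lemma}

\begin{proof}
For $k\leq K$, the ratio $F(m+k)/F(m)$ is an $O(K)$-Lipschitz function of $x_0+m\alpha\in\T^d$. Rounding this point to a grid of mesh $K^{-2}$ gives the first claim. The functions $\log(m/N)$ and $(m/N)^{-1}$ vary by $O(1/K)$ on $[m,m+K]$. Finally, $\theta\log(1+k/m)$ is a polynomial of degree $5$ in $k$ without constant term, up to an error $O(K^6/N)=O(1/K)$. It suffices to round its five coefficients modulo $2\pi$ to precision $K^{-6}$.
\end{proof}

\begin{lemma}\label{lem:phase}
If $g\in C^{r+d+1}$ and $N$ is large, there is $\Phi:[1,2]\times\T^d\to\R$ with $\|\Phi\|_{C^r}\leq N^3$ such that $F(m)=e(\Phi(m/N,m\alpha))$ for $N<m\leq2N$.
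\end{lemma}

\begin{proof}
Write $\xi'\cdot g(x)=h_0\cdot x+g_0(x)$ modulo $1$, with $h_0\in\Z^d$ and $g_0:\T^d\to\R$. Then $F(m)=e(P(m)+\sum_{j<m}g_0(x_0+j\alpha))$, where $P$ is a quadratic polynomial with coefficients in $[0,1]$. The function $P(Nt)$ has $C^r$ norm $O(N^2)$ on $[1,2]$.

For $h\in\Z^d$ let $\beta_h\in[-\frac12,\frac12]$ be congruent to $h\cdot\alpha$, and set
$$
\phi_h(t,x)=\frac{e(tN\beta_h)-1}{e(\beta_h)-1}\quad\text{if }|\beta_h|\leq\frac1N,\qquad
\phi_h(t,x)=\frac{e(h\cdot x)-1}{e(\beta_h)-1}\quad\text{otherwise},
$$
with $\phi_h=tN$ if $\beta_h=0$. In all cases $\phi_h(m/N,m\alpha)=\sum_{0\leq j<m}e(jh\cdot\alpha)$ and $\|\phi_h\|_{C^r}\ll N(1+|h|)^r$. Since $\widehat{g_0}(h)\ll(1+|h|)^{-r-d-1}$, we can take
$\Phi=P(Nt)+\operatorname{Re}\sum_h\widehat{g_0}(h)e(h\cdot x_0)\phi_h$.
\end{proof}

\section{Cancellation in weighted sums}\label{sec:words}

\begin{proposition}\label{prop:words}
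There are $\gamma\in(0,1)$ and $C_1$, depending only on $d$, such that the following hold for every $G$ of complexity at most $D$.
\begin{enumerate}
\item[(a)] If $1\leq Q\leq U^2$ and $\nu=\sum_{Q\leq q<2Q}x_qc_q/q$ with $|x_q|\leq1$, then $\langle G,\nu\rangle\ll Q^{-\gamma}$.
\item[(b)] If $\chi$ is a primitive character modulo $Q\leq U$ and $\nu(m)=\chi(m)\sum_{v\mid m,\,v\leq U^2}\lambda_v$ with $|\lambda_v|\leq1$, then $\langle G,\nu\rangle\ll Q^{-\gamma}L^{C_1}$.
\end{enumerate}
\end{proposition}

For a periodic function $\nu$ and $\mathbf k\in\{1,\dots,K\}^{2\ell}$, let $\mathcal C_\nu(\mathbf k)$ be the mean value of
$$
m\mapsto\prod_{i\leq\ell}\nu(m+k_i)\overline{\nu(m+k_{\ell+i})}.
$$
Call $\mathbf k$ \emph{unpaired} if some value occurs in it exactly once.

\begin{lemma}\label{lem:char}
If $\chi$ is primitive modulo $Q$ and $\mathbf k$ is unpaired, then $\mathcal C_\chi(\mathbf k)\ll K^{2\ell}Q^{-1/(7\ell)}$.
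\end{lemma}

\begin{proof}
Let $h$ run over the distinct entries of $\mathbf k$. Let $n_h$ be the multiplicity of $h$ in the first half of $\mathbf k$ minus its multiplicity in the second half. Suppose that $h_0$ occurs once, and put $\Delta=\prod_{h\neq h_0}|h-h_0|\leq K^{2\ell}$. By the Chinese remainder theorem and the bound $\prod_{p\mid Q}2\ell\ll Q^{o(1)}$, it suffices to prove
\begin{equation}\label{eq:local}
|\mathcal C_\chi(\mathbf k)|\leq2\ell\,p^{\,v-j/(6\ell)}\qquad\text{when }Q=p^j\text{ and }p^v\,\|\,\Delta .
\end{equation}
If $j=1$ we may assume $v=0$. Then $h_0$ is distinct from the other entries modulo $p$, and Weil's bound \cite[Theorem 11.23]{IK} gives $|\mathcal C_\chi(\mathbf k)|\leq2\ell p^{-1/2}$.

Let $j\geq2$ and $i=\lfloor j/2\rfloor\geq j/3$. We may assume $v<i$. By primitivity, $\chi(1+p^{j-i}y)=e(by/p^i)$ for some $b$ coprime to $p$. Replace $m$ by $m+p^{j-i}y$ and average over $y$. This shows that $|\mathcal C_\chi(\mathbf k)|$ is at most the density of solutions of
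$$
P(m):=\sum_hn_h\prod_{h'\neq h}(m+h')\equiv0\pmod{p^i}.
$$
Here $\deg P<2\ell$ and $|P(-h_0)|=\Delta$. Let $s=\lceil(i-v)/(2\ell)\rceil$. If there were $2\ell$ solutions that are pairwise incongruent modulo $p^s$, Lagrange interpolation at $-h_0$ would give $v\geq i-2\ell(s-1)>v$. So the density is at most $2\ell p^{-s}$, and \eqref{eq:local} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:words}]
In case (a), the identity $c_q(m)=\sum_{v\mid(q,m)}v\mu(q/v)$ gives $\nu(m)=\sum_{v\mid m,\,v\leq E}\lambda_v$ with $E=2Q$ and $|\lambda_v|\leq2$. In case (b) put $E=U^2$; we may assume that $\lambda_v=0$ unless $(v,Q)=1$. We claim that in both cases
\begin{equation}\label{eq:corr}
\mathcal C_\nu(\mathbf k)\ll(\log 2E)^{O(1)}\cdot
\begin{cases}1&\text{for all }\mathbf k,\\ K^{2\ell}Q^{-1/(7\ell)}&\text{for unpaired }\mathbf k.\end{cases}
\end{equation}
The first bound follows by expanding the divisor sums, since
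\begin{equation}\label{eq:lcm}
\sum_{v_1,\dots,v_{2\ell}\leq E}\frac{\tau([v_1,\dots,v_{2\ell}])}{[v_1,\dots,v_{2\ell}]}\leq\sum_{v\leq E^{2\ell}}\frac{\tau(v)^{2\ell+1}}v\ll(\log 2E)^{O(1)}.
\end{equation}
In case (b), $\mathcal C_\nu(\mathbf k)$ is the product of $\mathcal C_\chi(\mathbf k)$ and the corresponding mean for the divisor sum. So Lemma \ref{lem:char} gives the second bound.

In case (a), suppose for instance that $k_1$ occurs once. Expand $\nu(m+k_1)$ into Ramanujan sums and the other factors into divisor sums. The conditions $v_i\mid m+k_i$, $i\geq2$, define at most one class modulo $v=[v_2,\dots,v_{2\ell}]$. The mean of $c_q(m+k_1)$ on this class vanishes unless $q\mid v$. If $q\mid v$, then on this class
$$
|c_q(m+k_1)|\leq(q,m+k_1)\leq\prod_{i\geq2}(v_i,m+k_1)\leq\prod_{i\geq2}|k_1-k_i|\leq K^{2\ell}.
$$
By \eqref{eq:lcm}, $\mathcal C_\nu(\mathbf k)\ll K^{2\ell}Q^{-1}(\log2E)^{O(1)}$. This proves \eqref{eq:corr}.

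The product defining $\mathcal C_\nu(\mathbf k)$ is a sum of $O(E^{2\ell})$ bounded functions, each of period at most $UE^{2\ell}$. By the choice of $\delta$, its average over $(N,2N]$ is therefore $\mathcal C_\nu(\mathbf k)+O(N^{-1/2})$. Take $K=\lfloor Q^{1/(21\ell^2)}\rfloor$, so that $K^{2\ell}Q^{-1/(7\ell)}\leq K^{-\ell}$. All but $O(K^\ell)$ tuples $\mathbf k$ are unpaired. Hence
$$
\sum_{\omega\in\mathcal W_K}\frac1N\sum_{N<m\leq2N}\Big|\frac1K\sum_{k\leq K}\omega_k\nu(m+k)\Big|^{2\ell}\ll K^{D-\ell}(\log2E)^{O(1)} .
$$
Now replace $m$ by $m+k$ in $\langle G,\nu\rangle$ and average over $k\leq K$. Since $|\nu|\ll E$ and $|\nu|$ has average $O(\log 2E)$, we get
$$
\langle G,\nu\rangle\ll\frac1N\sum_{N<m\leq2N}\max_{\omega\in\mathcal W_K}\Big|\frac1K\sum_{k\leq K}\omega_k\nu(m+k)\Big|+\frac{\log2E}K+\frac{KE}N .
$$
By H\"older's inequality and $\ell=2D$, this is $\ll K^{-1/4}(\log2E)^{O(1)}$. Both assertions follow.
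\end{proof}

\part{Averages over primes}

\section{Auxiliary lemmas}\label{sec:lem}

In the first three lemmas $0<\kappa<1/2$, and $C$ is a sufficiently large constant depending only on the degree and the number of variables.

\begin{lemma}[Weyl, Vinogradov]\label{lem:WV}
Let $P(u)=\sum_{i\leq k}P_iu^i$ be a real polynomial and let $H\geq\kappa^{-C}$.
\begin{enumerate}
\item[(W)] If $|\sum_{u\in I}e(P(u))|\geq\kappa H$ for an interval $I\subset[-H,H]$, then there is $1\leq q\leq\kappa^{-C}$ with $\|qP_i\|\leq\kappa^{-C}H^{-i}$ for $1\leq i\leq k$.
\item[(V)] If $0<\epsilon\leq\kappa^C$ and $\|P(u)\|\leq\epsilon$ for at least $\kappa H$ integers $u\in[-H,H]$, then there is $1\leq q\leq\kappa^{-C}$ with $\|qP_i\|\leq\kappa^{-C}\epsilon H^{-i}$ for $0\leq i\leq k$.
\end{enumerate}
\end{lemma}

\begin{proof}
These are \cite[Proposition 4.3 and Lemma 4.5]{GT1}, after translating the interval and passing to the monomial basis. See also \cite[Section 2]{MSTT}. The case $i=0$ of (V) follows from the others by evaluating $qP$ at one of the given integers.
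\end{proof}

Call a lattice $\Gamma\subset\R^n$ \emph{$Z$-fine} if its dual lattice has no non-zero vector of length at most $Z$. By Mahler's transference theorem and Minkowski's second theorem \cite[Chapters V and VIII]{Ca}, such a lattice has a basis $v_1,\dots,v_n$ with
\begin{equation}\label{eq:basis}
|v_j|\ll1/Z,\qquad\prod_j|v_j|\asymp\covol\Gamma,\qquad\Big|\sum_ju_jv_j\Big|\asymp\sum_j|u_j||v_j| .
\end{equation}
In particular, a cube of side $\rho\geq1/Z$ contains $O(\rho^n/\covol\Gamma)$ lattice points.

\begin{lemma}[Weyl's inequality on a lattice]\label{lem:lattice}
Let $\Gamma\subset\R^n$ be $Z$-fine, with $Z\geq\kappa^{-C}$. Let $\Omega$ be a $\kappa^{-1}$-Lipschitz function supported in $[-2,2]^n$ with $|\Omega|\leq1$, and let $\Psi$ be a real polynomial of degree at most $k$, where $k\geq1$. Suppose that
$$
\Big|\sum_{y\in\Gamma}\Omega(y)e(\Psi(y))\Big|\geq\frac{\kappa}{\covol\Gamma}.
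$$
\begin{enumerate}
\item[(a)] We have $q\Psi=I+S$ for an integer $1\leq q\leq\kappa^{-C}$ and polynomials $I,S$ of degree at most $k$, where $S$ has height at most $\kappa^{-C}$ and $I$ has integer coefficients in the coordinates given by any basis of $\Gamma$.
\item[(b)] If the degree $k$ part of $\Psi$ has height at most $\kappa^CZ^k$, then it has height at most $\kappa^{-C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the basis \eqref{eq:basis} and write $\Psi(\sum u_jv_j)=P(\bu)=\sum_{\mathbf i}P_{\mathbf i}\bu^{\mathbf i}$. On the support of $\Omega$ we have $|u_j|\leq H_j$, where $H_j\asymp1/|v_j|\gg Z$. Cut this range into boxes whose sides are a small multiple of $\kappa^2H_j$, and replace $\Omega$ by a constant on each. For one box, $|\sum e(P(\bu))|\geq\kappa^{O(1)}\prod H_j$.

Thus (W) applies in the variable $u_1$ for a proportion $\kappa^{O(1)}$ of the tuples $(u_2,\dots,u_n)$. By pigeonholing we may assume that it gives the same $q$ for all of them. For $i\geq1$, the coefficient of $u_1^i$ in $qP$ is then a polynomial in $u_2,\dots,u_n$ that lies within $\kappa^{-O(1)}H_1^{-i}$ of an integer at all these tuples. Apply (V) in $u_2,\dots,u_n$ in turn, pigeonholing the multiplier each time. Repeat the argument with each variable in the role of $u_1$, and take the product of all the multipliers. We obtain $q\leq\kappa^{-O(1)}$ with
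$$
\|qP_{\mathbf i}\|\leq\kappa^{-O(1)}H_1^{-i_1}\cdots H_n^{-i_n}\quad\text{for all }\mathbf i,
$$
the case $\mathbf i=0$ being trivial. Define $I$ by rounding each $qP_{\mathbf i}$ to the nearest integer. The $u_j/H_j$ are linear forms on $\R^n$ with bounded coefficients, so (a) follows. Under the hypothesis of (b), the coefficients of $qP$ of degree $k$ are $O(q\kappa^C)$, hence less than $1/2$ in modulus. So $I$ has no terms of degree $k$, and (b) follows from (a).
\end{proof}

The next lemma combines the conclusions of Lemma \ref{lem:lattice}(a) for many dilates of one polynomial.

\begin{lemma}\label{lem:descent}
Let $XY=N$ with $X,Y\geq\kappa^{-C}$. Let $\lambda:\R^2\to\R^n$ be linear, and let $P(m,b,\bu)$ be a real polynomial of degree at most $k$, where $\bu=(u_1,\dots,u_n)$. Suppose that for at least $\kappa X$ integers $a\in(X,2X]$ there is a polynomial $S_a$ of degree at most $k$ and height at most $\kappa^{-1}$ with
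\begin{equation}\label{eq:desc}
P(ab,b,\bu)-S_a\big(b/Y,\bu+\lambda(ab,b)\big)\in\Z[b,\bu].
\end{equation}
Then there are $1\leq q\leq\kappa^{-C}$ and a polynomial $S$ of degree at most $k$ and height at most $\kappa^{-C}$ with
$$
qP(m,b,\bu)-S\big(m/N,b/Y,\bu+\lambda(m,b)\big)\in\Z[m,b,\bu].
$$
\end{lemma}

\begin{proof}
We use induction on an upper bound $J$ for the degrees of $P$ and of all the $S_a$ in their last $n$ variables. For $J=-1$ all these polynomials vanish and there is nothing to prove.

Let $J\geq0$. For $|\bj|=J$, let $P_\bj(m,b)$ and $S_{a,\bj}(s)$ be the coefficients of $\bu^\bj$ in $P(m,b,\bu)$ and $S_a(s,\bu)$. By \eqref{eq:desc},
\begin{equation}\label{eq:top}
P_\bj(ab,b)-S_{a,\bj}(b/Y)\in\Z[b].
\end{equation}
Write $P_\bj=\sum_{h\leq i}P_{\bj,h,i}m^hb^{i-h}$. Then $\|\sum_hP_{\bj,h,i}a^h\|\leq\kappa^{-1}Y^{-i}$ for each of our $a$. Applying (V) for all $\bj$ and all $i\geq1$, we find $q\leq\kappa^{-O(1)}$ with
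$$
\|qP_{\bj,h,i}\|\leq\kappa^{-O(1)}X^{-h}Y^{-i}=\kappa^{-O(1)}N^{-h}Y^{-(i-h)}.
$$
This holds trivially for $i=0$ as well. So $qP_\bj(m,b)=I_\bj(m,b)+R_\bj(m/N,b/Y)$, where $I_\bj$ has integer coefficients, $R_\bj$ has height $\kappa^{-O(1)}$, and both have degree at most $k-J$.

By \eqref{eq:top}, $qS_{a,\bj}(b/Y)-R_\bj(ab/N,b/Y)$ lies in $\Z[b]$. Its coefficient of $b^i$ is at most $\kappa^{-O(1)}Y^{-i}$ in modulus, so it is a constant integer of size $\kappa^{-O(1)}$. After passing to $\kappa^{O(1)}X$ values of $a$, these integers do not depend on $a$. Moving them from $I_\bj$ to $R_\bj$, we arrange that $qS_{a,\bj}(b/Y)=R_\bj(ab/N,b/Y)$. Now put
$$
P'=qP-\sum_{|\bj|=J}\Big(I_\bj(m,b)\bu^\bj+R_\bj(m/N,b/Y)(\bu+\lambda(m,b))^\bj\Big).
$$
This polynomial has degree less than $J$ in $\bu$. It satisfies \eqref{eq:desc} with $S_a$ replaced by $qS_a-q\sum_{|\bj|=J}S_{a,\bj}\bu^\bj$. The induction hypothesis for $P'$, with $\kappa^{O(1)}$ in place of $\kappa$, completes the proof.
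\end{proof}

\begin{lemma}[Markov and Remez inequalities]\label{lem:remez}
Let $W$ be a real polynomial of degree at most $r$, let $\cQ\subset\R^n$ be a cube of side $\rho$, and put $\|W\|_\cQ=\sup_\cQ|W|$. Then $|\nabla W|\ll_{n,r}\rho^{-1}\|W\|_\cQ$ on $\cQ$. For $0<\epsilon<1$, the subset of $\cQ$ on which $|W|<\epsilon\|W\|_\cQ$ has volume $O_n(\epsilon^{1/r}\rho^n)$.
\end{lemma}

\begin{proof}
The first bound follows by rescaling from the equivalence of norms in finite dimension. The second is the inequality of Brudnyi and Ganzburg \cite{BG}.
\end{proof}

\begin{lemma}\label{lem:vdc}
There is $c_0=c_0(d)\in(0,1)$ such that the following holds. Let $|G|\leq1$ have period $q\leq X^{1/2}$, let $|\theta|\leq X^{5/\delta}$, and let $I\subset[X,2X]$ be an interval. Then
$$
\sum_{m\in I}G(m)m^{i\theta}=\E G\int_Iu^{i\theta}\,du+O(X^{1-c_0}).
$$
\end{lemma}

\begin{proof}
Split the sum into classes modulo $q$. If $|\theta|\leq X^{1/4}$, compare each sum with an integral, at a cost $O(1+|\theta|)$. Otherwise the integral is $O(X^{3/4})$. In that case put $H=X/q$ and choose $2\leq j\ll1$ so that $\lambda=|\theta|H^{-j}$ lies in $[H^{-7/4},H^{-3/4}]$. On each class the $j$th derivative of the phase has size $\asymp\lambda$. Van der Corput's estimate \cite[Theorems 5.9 and 5.13]{Ti} bounds the sum over the class by
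$O(H\lambda^{1/(2^j-2)}+H^{1-2^{2-j}}\lambda^{-1/(2^j-2)})$, which saves a fixed power of $H$.
\end{proof}

\begin{lemma}\label{lem:VK}
Let $A\geq1$. If $\chi$ has modulus at most $(\log X)^A$ and $|\theta|\leq X^A$, then
$\sum_{a\leq X}\mu(a)\chi(a)a^{i\theta}\ll_AX(\log X)^{-A}$.
\end{lemma}

\begin{proof}
This is the standard consequence of the Vinogradov--Korobov zero-free region for $L(s,\chi)$ and Siegel's theorem. See \cite[Chapter 9]{Mo2} and \cite[Section 3]{MSTT}.
\end{proof}

\section{Type II sums for smooth phases}\label{sec:II}

For a function $G$ on the integers of $(N,2N]$, extended by zero, define the seminorm
$$
\|G\|_\II=\sup_{|\beta_a|,|\beta'_b|\leq1}\frac1N\Big|\sum_{a,b>U}\beta_a\beta'_bG(ab)\Big| .
$$

\begin{definition}
A \emph{model of size $R$} is a function
$$
\Xi(t,m)=\sum_{j\leq R}t^{i\theta_j}\psi_j(t)G_j(m)\qquad(t>0,\ m\in\Z)
$$
with $|\Xi|\leq1$ everywhere. Here $|\theta_j|\leq N^4$, each $\psi_j$ is supported in $(1,2)$ and has $\|\psi_j\|_{C^2}\leq R$, and each $G_j$ has period at most $R$ and $|G_j|\leq1$.
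\end{definition}

The goal of this section is the following result.

\begin{proposition}\label{prop:model}
For every $\varepsilon>0$ there are an integer $r$ and $c>0$, depending only on $d$ and $\varepsilon$, such that the following holds for large $N$. If $\alpha\in\R^d$ and $\Phi:[1,2]\times\T^d\to\R$ satisfies $\|\Phi\|_{C^r}\leq N^3$, then there is a model $\Xi$ of size $N^\varepsilon$ with
$$
\big\|e(\Phi(m/N,m\alpha))-\Xi(m/N,m)\big\|_\II\leq N^{-c}.
$$
\end{proposition}

We shall use three properties of the seminorm.
\begin{enumerate}
\item[(N1)] We have $\|G\|_\II\ll L\sup|G|$ and $\|G\|_\II\leq N^{-1+o(1)}\sum_m|G(m)|$.
\item[(N2)] Multiplying $G$ by $(m/N)^{i\theta}$ does not change $\|G\|_\II$. Multiplying by $\psi(m/N)$ costs a factor $O(\|\psi\|_{C^2[1,2]})$. Multiplying by a function of period $q$ bounded by $1$ costs a factor at most $q^2$.
\item[(N3)] Suppose that $|G|\leq1$ and $\|G\|_\II\geq\kappa^{1/3}$, where $\kappa\leq L^{-9}$. Then there are $X,Y\geq U/2$ with $XY=N$ such that
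\begin{equation}\label{eq:pairs}
\Big|\sum_bG(ab)\overline{G(a'b)}\Big|\geq\kappa Y
\end{equation}
for at least $\kappa X^2$ pairs $a,a'\in(X,2X]$.
\end{enumerate}
Property (N1) follows from the divisor bounds. For (N2), use Mellin inversion for a compactly supported extension of $\psi$, and split $a$ and $b$ into classes modulo $q$. For (N3), localize $a$ to a dyadic interval and apply the Cauchy--Schwarz inequality in $b$. The left sides of \eqref{eq:pairs} then add up to $\gg\kappa^{2/3}L^{-2}X^2Y$, and each is at most $2Y$.

\subsection{Reduction to an irrational rotation}

Call $\alpha\in\R^n$ \emph{$H$-irrational} if $\|h\cdot\alpha\|\geq H/N$ for all $h\in\Z^n$ with $0<|h|\leq H$. For $n=0$ this condition is vacuous.

\begin{proposition}\label{prop:irr}
Let $0<\eta\leq\delta$. There are $k$, $C_2$ and $\sigma_0>0$, depending only on $d$ and $\eta$, with the following property. Fix $0<\sigma\leq\sigma_0$ and $r\geq\max(k+2,4/\sigma)$, let $N$ be large, and put $M=\lceil N^\sigma\rceil$. Let $0\leq n\leq d$, let $\alpha\in\R^n$ be $N^\eta$-irrational, and let $\Phi:[1,2]\times\T^n\to\R$ satisfy $|\nabla^j\Phi|\ll N^3M^j$ for $j\leq r$. Then
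$$
e(\Phi(m/N,m\alpha))=\Xi(m/N,m)+F_1(m)+F_2(m)\qquad(N<m\leq2N),
$$
where $\Xi$ is a model of size $M^{C_2}$, $\|F_1\|_\II\leq M^{-4}$, and
\begin{equation}\label{eq:F2}
\sum_{m\equiv m_0\ (\mathrm{mod}\ q)}|F_2(m)|\ll\frac NqM^{-1/r}\quad\text{for all }q\leq M\text{ and all }m_0 .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:model}, assuming Proposition \ref{prop:irr}]
Put $\eta_{d+1}=\delta$. Given $\eta_{i+1}$, let $k,C_2,\sigma_0$ be the constants for $\eta=\eta_{i+1}$, and choose $\eta_i>0$ with
$$
\eta_i\leq\eta_{i+1}/3,\qquad2\eta_i\leq\sigma_0,\qquad2(C_2+1)\eta_i<\varepsilon .
$$
This defines $\eta_d,\dots,\eta_0$. Take $r\geq2/\eta_0$ that is at least $k+2$ for each of the values of $k$ that occurred.

Suppose that $\alpha\in\R^n$ is not $H$-irrational. Then $h\cdot\alpha=b+v/N$ with $0<|h|\leq H$, $b\in\Z$ and $|v|\leq H$. If, say, $h_n\neq0$, put $\alpha'_j=\alpha_j/h_n$ for $j<n$. Then
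$$
\alpha_j=h_n\alpha_j'\quad(j<n),\qquad\alpha_n=-\sum_{j<n}h_j\alpha'_j+\frac b{h_n}+\frac v{h_nN}.
$$
Starting from the given $\alpha\in\R^d$, make this substitution with $H=N^{\eta_1},N^{\eta_2},\dots$ for as long as possible. After $i$ steps, for some $0\leq i\leq d$, we reach an $N^{\eta_{i+1}}$-irrational vector $\alpha'\in\R^{d-i}$ with
$$
\alpha=\mathbf A\alpha'+\mathbf b/q+\mathbf v/N .
$$
Here $\mathbf A$ is an integer matrix and $\mathbf b\in\Z^d$. The positive integer $q$ and the entries of $\mathbf A$ and $\mathbf v$ are $O(N^{\eta_1+\dots+\eta_i})$, hence at most $M=\lceil N^{2\eta_i}\rceil$ in modulus.

For $m\equiv m_0\pmod q$ we have $\Phi(m/N,m\alpha)=\Phi_{m_0}(m/N,m\alpha')$, where
$$
\Phi_{m_0}(t,x)=\Phi(t,\mathbf Ax+m_0\mathbf b/q+t\mathbf v).
$$
Proposition \ref{prop:irr} applies to each $\Phi_{m_0}$ and gives a model $\Xi_{m_0}$. Then $\Xi=\sum_{m_0\bmod q}1_{m\equiv m_0}\Xi_{m_0}$ is a model of size $M^{C_2+1}\leq N^\varepsilon$. By (N1), (N2) and \eqref{eq:F2}, the error has seminorm at most $q^3M^{-4}+N^{o(1)}M^{-1/r}\leq N^{-\eta_0/r}$.
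\end{proof}

The rest of the section proves Proposition \ref{prop:irr}. Let $Z=N^{c_1\eta}$, where $c_1=c_1(d)>0$ is small enough for Lemma \ref{lem:fine} below. Fix $k\geq d+3$ with $Z^k\geq N^{10}$.

From here to the end of the section, \emph{exponents written as $O(1)$ depend only on $d$ and $k$}. They do not depend on $r$ or $\sigma$, although multiplicative constants may. We choose $\sigma_0$ so small that each of the finitely many quantities $M^{O(1)}$ below is at most $Z^{1/10}$.

For $X,Y\geq U/2$ with $XY=N$, and integers $a,a'\in(X,2X]$, let
$$
\Gamma_{a,a'}=\{(b/Y,\ ab\alpha+\bu,\ a'b\alpha+\bu'):b\in\Z,\ \bu,\bu'\in\Z^n\}\subset\R^{2n+1}.
$$
This lattice has covolume $1/Y$.

\begin{lemma}\label{lem:fine}
\begin{enumerate}
\item[(a)] The lattice $\Gamma_{a,a'}$ is $Z$-fine for all but $O(X^2/Z)$ pairs $a,a'$.
\item[(b)] If $h\in\Z^n$, $0<|h|\leq Z$ and $1\leq q\leq Z$, then $\|e(mh\cdot\alpha/q)\|_\II\leq1/Z$.
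\end{enumerate}
\end{lemma}

\begin{proof}
(a) The dual vectors are $(Y(j-ah\cdot\alpha-a'h'\cdot\alpha),h,h')$ with $j\in\Z$ and $h,h'\in\Z^n$. As $Y>Z$, a non-zero one of length at most $Z$ has $(h,h')\neq0$ and
$\|ah\cdot\alpha+a'h'\cdot\alpha\|\leq Z/Y$.
Fix $(h,h')$, say with $h\neq0$, and fix $a'$. If this inequality held for $2Z^{-2n-1}X$ values of $a$, then (V) would give $q'\leq Z^{O_d(1)}$ with $\|q'h\cdot\alpha\|\leq Z^{O_d(1)}/N$. For small $c_1$ this contradicts the irrationality of $\alpha$. Summing over $a'$ and the $O(Z^{2n})$ choices of $(h,h')$ proves (a).

(b) Suppose not. By (N3) and the bound for a geometric sum, $\|(a-a')h\cdot\alpha/q\|\leq Z^3/Y$ for at least $Z^{-3}X^2$ pairs. Fix a suitable $a'$, apply (V) in $a$, and multiply by $q$. This gives the same contradiction.
\end{proof}

\subsection{Decomposition into cubes}

Tile $[1,2]\times[0,1]^n$ by \emph{large} cubes of side $M^{-2}$, and tile each of them by \emph{small} cubes of side $M^{-4}$. On a large cube $\cQ$, let $P(t,x)$ be the Taylor polynomial of $\Phi$ of degree $r-1$ at the centre. Since $M^r\geq N^4$, on $\cQ$ we have
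\begin{equation}\label{eq:taylor}
\Phi=P+O(1/N),\qquad|\nabla^jP|\ll N^3M^j .
\end{equation}
Let $\mathcal D$ be the set of partial derivatives of $P$ of order $k$ that involve at least one of the variables $x_i$, and let $W_*=\partial_t(t^k\partial_t^kP)$. These polynomials have degree less than $r$. Put
$$
V'=\max_{W\in\mathcal D}\|W\|_\cQ,\qquad V=\max(V',\|W_*\|_\cQ)\leq N^4,
$$
with $V'=0$ if $n=0$.

Call a small cube $\cB\subset\cQ$ \emph{good} if it contains a point at which $|W|\geq\|W\|_\cQ/M$ for all $W\in\mathcal D\cup\{W_*\}$. By Lemma \ref{lem:remez}, the other small cubes have total volume $O(M^{-1/r})$, and
\begin{equation}\label{eq:good}
|W|\geq\frac{\|W\|_\cQ}{2M}\quad\text{throughout a good cube, for all }W\in\mathcal D\cup\{W_*\}.
\end{equation}
For each good $\cB$ choose a smooth function $0\leq\psi_\cB\leq1$, supported in the interior of $\cB$, with $|\nabla^j\psi_\cB|\ll M^{5j}$ and $\int\psi_\cB\geq(1-O(1/M))\operatorname{vol}\cB$. Define
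$$
F_\cB(m)=\sum_{\bu\in\Z^n}\big(\psi_\cB\,e(P)\big)(m/N,m\alpha+\bu),\qquad F_2(m)=e(\Phi(m/N,m\alpha))-\sum_{\cB\text{ good}}F_\cB(m).
$$

Let $\psi$ be the function $\sum_\cB\psi_\cB$, extended periodically in $x$. By \eqref{eq:taylor}, $|F_2(m)|\leq1-\psi(m/N,m\alpha)+O(1/N)$. Expand $\psi$ into a Fourier series in $x$. Its $h$th coefficient has $C^1$ norm at most $M^{O(1)}(1+|h|)^{-n-1}$ as a function of $t$. For $0<|h|\leq Z$ and $q\leq M$ we have $\|qh\cdot\alpha\|\geq N^{\eta-1}$. Summing by parts for these $h$, and bounding the terms with $|h|>Z$ trivially, we obtain
$$
\sum_{m\equiv m_0\ (\mathrm{mod}\ q)}\psi(m/N,m\alpha)=\frac Nq\int_{[1,2]\times\T^n}\psi+O(M^{O(1)}N/Z).
$$
The integral is $1-O(M^{-1/r})$, so \eqref{eq:F2} holds.

There are at most $M^{4d+4}$ small cubes, and $\sum_\cB\int\psi_\cB(t,x)\,dx\leq1$ for every $t$. So Proposition \ref{prop:irr} follows by summing the next lemma over the good cubes.

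\begin{lemma}\label{lem:cube}
For each good cube $\cB$ there is a model $\Xi_\cB$ of size $M^{O(1)}$ with
$$
|\Xi_\cB(t,m)|\leq\int\psi_\cB(t,x)\,dx,\qquad\|F_\cB(m)-\Xi_\cB(m/N,m)\|_\II\leq M^{-4d-8}.
$$
\end{lemma}

\subsection{Proof of Lemma \ref{lem:cube}}

If $\|F_\cB\|_\II\leq M^{-4d-8}$ we take $\Xi_\cB=0$. Otherwise apply (N3) with $\kappa=M^{-12d-24}$. By Lemma \ref{lem:fine}(a), there are at least $\kappa X^2/2$ pairs $a,a'$ such that \eqref{eq:pairs} holds for $F_\cB$, the lattice $\Gamma_{a,a'}$ is $Z$-fine, and $|a-a'|\geq\kappa X/10$. We consider only such pairs.

\subsubsection{Removing a logarithm}
Put $P_1=P-\frac\theta{2\pi}\log t$, with $\theta$ chosen so that $\partial_t^kP_1$ vanishes at the centre of $\cB$. By \eqref{eq:taylor}, $|\theta|\leq N^4$. The function $E=t^k\partial_t^kP_1$ differs from $t^k\partial_t^kP$ by a constant. Hence, by Lemma \ref{lem:remez},
\begin{equation}\label{eq:E}
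\partial_tE=W_*,\qquad\nabla_xE=t^k\partial_t(\partial_t^{k-1}\nabla_xP)\ll M^2V'\quad\text{on }\cB .
\end{equation}
In particular $E\ll V$ on $\cB$. The other derivatives of $P_1$ of order $k$ belong to $\mathcal D$. Therefore
\begin{equation}\label{eq:P1}
|\nabla^kP_1|\ll V,\qquad|\nabla^{k+1}P_1|\ll M^2V\quad\text{on }\cB .
\end{equation}
The factor $t^{i\theta}$ contributes only the constant $(a/a')^{i\theta}$ to the sum in \eqref{eq:pairs}. So
\begin{equation}\label{eq:latsum}
\Big|\sum_{y\in\Gamma_{a,a'}}\Omega(y)e(\Psi(y))\Big|\geq\kappa Y,
\end{equation}
where for $y=(s,x,x')$ we write $t=as/X$, $t'=a's/X$ and
$$
\Omega(y)=\psi_\cB(t,x)\psi_\cB(t',x'),\qquad\Psi(y)=P_1(t,x)-P_1(t',x').
$$
The function $\Omega$ is $O(M^5)$-Lipschitz. It is supported in the convex set
$$
\mathcal K=\{y:(t,x),(t',x')\in\cB\}\subset[\tfrac12,2]\times[0,1]^{2n}.
$$

\subsubsection{The derivatives of order $k$ are small}
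We show that $V\leq M^{O(1)}$, using a single pair $a,a'$. We may assume that $V^{1/(2k+1)}\geq M^3/\kappa$. First we claim that
\begin{equation}\label{eq:Psi}
\kappa V/M\ll|\nabla^k\Psi|\ll V,\qquad|\nabla^{k+1}\Psi|\ll M^2V\quad\text{on }\mathcal K .
\end{equation}
The upper bounds follow from \eqref{eq:P1}. For every $W\in\mathcal D$, one of the derivatives of $\Psi$ of order $k$ equals $(a/X)^jW(t,x)$ for some $0\leq j<k$. If $V'\geq\kappa V$, the lower bound therefore follows from \eqref{eq:good}. If $V'<\kappa V$, then $V=\|W_*\|_\cQ$, and $W_*$ has constant sign on $\cB$. Since $|t-t'|\geq\kappa/20$, it follows from \eqref{eq:good} and \eqref{eq:E} that
$$
|s^k\partial_s^k\Psi|=|E(t,x)-E(t',x')|\geq\frac\kappa{20}\cdot\frac V{2M}-O(M^2V'\cdot M^{-4})\gg\frac{\kappa V}M .
$$
This proves \eqref{eq:Psi}.

Put $\rho=V^{-2/(2k+1)}$, so that $1\geq\rho\geq N^{-4/k}\geq Z^{-2/5}$. Take a partition of unity on $\mathcal K$ consisting of $O(\rho^{-2n-1})$ functions, each $O(1/\rho)$-Lipschitz and supported in a cube of side $2\rho$. By \eqref{eq:latsum}, one of them, say $\phi$, satisfies
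\begin{equation}\label{eq:piece}
\Big|\sum_{y\in\Gamma_{a,a'}}\phi(y)\Omega(y)e(\Psi(y))\Big|\gg\kappa Y\rho^{2n+1}.
\end{equation}
This sum has $O(Y\rho^{2n+1})$ non-zero terms. Let $y_0$ be a lattice point giving one of them. On the support of $\phi\Omega$, the function $\Psi$ differs from its Taylor polynomial $\Psi_0$ of degree $k$ at $y_0$ by
$$
O(M^2V\rho^{k+1})=O(M^2V^{-1/(2k+1)})=O(\kappa/M).
$$
So \eqref{eq:piece} also holds for $\Psi_0$.

Substitute $y=y_0+\rho y'$. The lattice $\rho^{-1}\Gamma_{a,a'}$ is $\rho Z$-fine, with $\rho Z\geq Z^{3/5}$. By \eqref{eq:Psi}, the height $\mathfrak h$ of the degree $k$ part of $\Psi_0(y_0+\rho y')$ satisfies
$$
\kappa M^{-1}V^{1/(2k+1)}\ll\mathfrak h\ll V\rho^k\leq N^{-6}(\rho Z)^k .
$$
Lemma \ref{lem:lattice}(b), applied with $\kappa^2$ in place of $\kappa$, gives $\mathfrak h\leq M^{O(1)}$. Hence $V\leq M^{O(1)}$.

\subsubsection{The remaining polynomial is rational}
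Let $P_2$ be the Taylor polynomial of $P_1$ of degree $k-1$ at the centre of $\cB$. By \eqref{eq:P1}, we now have $\|P_1-P_2\|_{C^k(\cB)}\leq M^{O(1)}$. In \eqref{eq:latsum}, absorb the two factors coming from $e(P_1-P_2)$ into $\Omega$. The new weight is $M^{O(1)}$-Lipschitz. For each of our pairs, Lemma \ref{lem:lattice}(a) then gives $q_0\leq M^{O(1)}$ and a polynomial $S_{a,a'}$ of degree at most $k$ and height $M^{O(1)}$ such that
$$
q_0P_2\Big(\frac{ab}N,ab\alpha+\bu\Big)-q_0P_2\Big(\frac{a'b}N,a'b\alpha+\bu'\Big)-S_{a,a'}\Big(\frac bY,ab\alpha+\bu,a'b\alpha+\bu'\Big)
$$
belongs to $\Z[b,\bu,\bu']$. By pigeonholing, fix $a'$ and $q_0$ for which this holds for $M^{-O(1)}X$ values of $a$. Apply Lemma \ref{lem:descent} to the polynomial
$$
q_0P_2(m/N,m\alpha+\bu)-q_0P_2(a'b/N,a'b\alpha+\bu'),
$$
with $\lambda(m,b)=(m\alpha,a'b\alpha)$. In the resulting identity set $b=0$ and $\bu'=0$, and split the constant term into its integer and fractional parts. We obtain
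$$
qP_2(m/N,m\alpha+\bu)=I(m,\bu)+S(m/N,m\alpha+\bu),
$$
where $1\leq q\leq M^{O(1)}$, $I\in\Z[m,\bu]$, and $S$ has degree at most $k$ and height $M^{O(1)}$.

\subsubsection{Conclusion}
Put $\psi_1=\psi_\cB\,e(P_1-P_2+S/q)$. Then $|\psi_1|=\psi_\cB$, $\|\psi_1\|_{C^k}\leq M^{O(1)}$, and with $t=m/N$,
$$
F_\cB(m)=t^{i\theta}\sum_{\bu\in\Z^n}\psi_1(t,m\alpha+\bu)\,e(I(m,\bu)/q).
$$
Split $\bu$ into classes modulo $q$ and apply Poisson summation. Writing $\widehat{\psi_1}$ for the Fourier transform in $x$, we get
$$
F_\cB(m)=t^{i\theta}\sum_{h\in\Z^n}\widehat{\psi_1}(t,h/q)\,G_h(m)\,e(mh\cdot\alpha/q),\qquad G_h(m)=\frac1{q^n}\sum_{\bu\bmod q}e\Big(\frac{I(m,\bu)+h\cdot\bu}q\Big).
$$
Each $G_h$ has period $q$ and $|G_h|\leq1$. Since $k\geq n+3$, we have $\|\widehat{\psi_1}(\cdot,h/q)\|_{C^2}\leq M^{O(1)}(1+|h|)^{-n-1}$.

Use (N2) and Lemma \ref{lem:fine}(b) for $0<|h|\leq Z$, and (N1) for $|h|>Z$. The terms with $h\neq0$ have total seminorm at most $M^{O(1)}L/Z\leq M^{-4d-8}$. So $\Xi_\cB(t,m)=t^{i\theta}\widehat{\psi_1}(t,0)G_0(m)$ has the required properties. This proves Lemma \ref{lem:cube}, and with it Propositions \ref{prop:irr} and \ref{prop:model}. \qed

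\section{The model along primes}\label{sec:model}

Put $\varepsilon=\delta c_0/100$ and $R=N^\varepsilon$. Let $r$ and $c$ be given by Proposition \ref{prop:model}; we may assume $c\leq\varepsilon$. We define
$$
r(d)=r+d+1 .
$$
From now on $g\in C^{r(d)}$, $f$ is a character and $F(m)=f(T^mz)$. By Lemma \ref{lem:phase} and Proposition \ref{prop:model}, there is a model $\Xi$ of size $R$ such that
\begin{equation}\label{eq:sharp}
\|F-F^\sharp\|_\II\leq N^{-c},\qquad F^\sharp(m):=\Xi(m/N,m).
\end{equation}
Vaughan's identity \cite[Proposition 13.4]{IK} gives $\Lambda=\Lambda^\I+\Lambda^\II$ on $(N,2N]$, where
$$
\Lambda^\I(m)=\sum_{v\mid m}\lambda_v(m/N),\qquad\lambda_v(t)=1_{v\leq U}\,\mu(v)\log\frac{Nt}v-\sum_{\substack{ab=v\\a,b\leq U}}\mu(a)\Lambda(b),
$$
$$
\Lambda^\II(m)=\sum_{\substack{ab=m\\a,b>U}}\mu(a)\beta_b,\qquad\beta_b=\sum_{v\mid b,\ v>U}\Lambda(v).
$$
Both $\lambda_v(t)$ and $\beta_b$ are $O(L)$, and $\lambda_v=0$ for $v>U^2$. In this section we prove the following.

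\begin{proposition}\label{prop:II}
The sum $\langle\Lambda^\II,F\rangle$ is negligible.
\end{proposition}

\subsection{Type I sums}

Since $1_{v\mid m}=v^{-1}\sum_{q\mid v}c_q(m)$, we have
\begin{equation}\label{eq:yq}
\sum_{v\mid m}\lambda_v(t)=\sum_{q\leq U^2}y_q(t)c_q(m),\qquad y_q(t)=\sum_{q\mid v}\frac{\lambda_v(t)}v=y_q'+y_q''\log t,
\end{equation}
with $y_q',y_q''\ll L^2/q$.

\begin{lemma}\label{lem:yq}
For $q\leq U^{1/2}$, $1\leq t\leq2$ and every $A$, we have
$y_q(t)=\mu(q)/\varphi(q)+O_A(\tau(q)q^{-1}L^{-A})$.
\end{lemma}

\begin{proof}
For $X\geq U^{1/2}$,
$$
\sum_{\substack{a\leq X\\(a,q)=1}}\frac{\mu(a)}a\ll_A\frac{\tau(q)}{L^A},\qquad\sum_{\substack{a\leq X\\(a,q)=1}}\frac{\mu(a)\log a}a=-\frac q{\varphi(q)}+O_A\Big(\frac{\tau(q)}{L^A}\Big).
$$
For $q=1$ these are forms of the prime number theorem. The general case follows because $\mu1_{(\cdot,q)=1}$ is the convolution of $\mu$ with the indicator of $\{b:b\mid q^\infty\}$, and $\sum_{b\mid q^\infty}b^{-1/2}\ll\tau(q)$. Writing $v=qa$, we see that the first term of $\lambda_v$ contributes $\mu(q)/\varphi(q)$ with an admissible error. In the second term $a$ runs over multiples of $q/(q,b)$. So it contributes
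$$
\ll_A\frac{\tau(q)}{qL^A}\sum_{b\leq U}\frac{\Lambda(b)(q,b)}b\ll\frac{\tau(q)}{qL^{A-1}}.\qedhere
$$
\end{proof}

Next, let $\nu(m)=G(m)\sum_{v\mid m,\,v\leq U^2}x_v$, where $|x_v|\leq1$ and $|G|\leq1$ has period at most $R^2$. For $|\theta|\leq N^6$ and $\psi\in C^1[1,2]$ we have
\begin{equation}\label{eq:typeI}
\big\langle\nu,(m/N)^{i\theta}\psi(m/N)\big\rangle=\E\nu\int_1^2t^{i\theta}\psi(t)\,dt+O(R^{-10}\|\psi\|_{C^1}).
\end{equation}
To see this, write $m=vm'$, apply Lemma \ref{lem:vdc} with $X=N/v\geq N^{1/2}$, and sum by parts. The total error is $O(LN^{-c_0/2}\|\psi\|_{C^1})$.

\subsection{The coefficients of the model}

Below, $\chi$ denotes a primitive character and $q_\chi$ its conductor. For $G$ of period $q$, let $\widehat G(\chi)$ be the average of $G\overline\chi$ over the reduced residues modulo any common multiple of $q$ and $q_\chi$. It vanishes unless $q_\chi\mid q$, and $G(m)=\sum_\chi\widehat G(\chi)\chi(m)$ whenever $(m,q)=1$. If $q\leq R$, then
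\begin{equation}\label{eq:repr}
\widehat G(\chi)=\E(G\nu_\chi),\qquad\text{where}\quad\nu_\chi=\frac{q_\chi}{\varphi(q_\chi)}\,\overline\chi\sum_{\substack{s\leq R\\(s,q_\chi)=1}}\frac{\mu(s)}{\varphi(s)}c_s .
\end{equation}
Indeed, $G\overline\chi$ has period $qq_\chi$, so only the terms with $s\mid q$ contribute to the mean. The sum over these $s$ equals $\prod_{p\mid q,\,p\nmid q_\chi}\frac p{p-1}1_{p\nmid m}$.

Let $\Xi_\chi(t)=\widehat{\Xi(t,\cdot)}(\chi)=\sum_jt^{i\theta_j}\psi_j(t)\widehat{G_j}(\chi)$. Then $|\Xi_\chi|\leq1$, and $\Xi_\chi=0$ unless $q_\chi\leq R$. All sums over $\chi$ are restricted to these characters, of which there are at most $R^2$. Put
$$
F^\natural(m)=\sum_\chi\chi(m)\Xi_\chi(m/N),\qquad\widetilde\Xi_\chi(\theta)=\int_1^2\Xi_\chi(t)t^{-1-i\theta}\,dt .
$$
Note that $F^\natural(p)=F^\sharp(p)$ for all primes $p>N$.

\begin{lemma}\label{lem:coef}
For $|\theta|\leq N^5$ we have $\widetilde\Xi_\chi(\theta)\ll L^{C_1+4}q_\chi^{-\gamma}+L^4N^{-c}$.
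\end{lemma}

\begin{proof}
Define the test function
$$
\nu(m)=\nu_\chi(m)\cdot\Big(\sum_{U<p\leq2U}\frac1p\Big)^{-1}\sum_{U<p\leq2U}1_{p\mid m}.
$$
The factor multiplying $\nu_\chi$ has mean $1$, and its period has no prime factor up to $R$. So \eqref{eq:repr} remains true with $\nu$ in place of $\nu_\chi$. Expanding the Ramanujan sums, we also find that
\begin{equation}\label{eq:nu}
\nu(m)=\overline\chi(m)\sum_{a\mid m,\ U<a\leq2RU}x_a,\qquad x_a\ll L^4 .
\end{equation}
Put $\nu_\theta(m)=\nu(m)(m/N)^{-1-i\theta}$. Applying \eqref{eq:typeI} to each term of the model gives
$$
\langle F^\sharp,\nu_\theta\rangle=\widetilde\Xi_\chi(\theta)+O(1/R).
$$
In \eqref{eq:nu} both $a$ and $m/a$ exceed $U$. Hence $\langle F-F^\sharp,\nu_\theta\rangle\ll L^4N^{-c}$, by \eqref{eq:sharp} and (N2). Finally, $F(m)(m/N)^{-1-i\theta}$ has complexity at most $D$ by Lemma \ref{lem:compl}. So Proposition \ref{prop:words}(b) gives $\langle F,\nu_\theta\rangle\ll L^{C_1+4}q_\chi^{-\gamma}$.
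\end{proof}

\begin{lemma}\label{lem:natural}
The sum $\langle\Lambda^\II,F^\natural\rangle$ is negligible.
\end{lemma}

\begin{proof}
Split the sum into $O(L)$ ranges $X<a\leq2X$, $Y<b\leq2Y$, with $X,Y\geq U$ and $XY\asymp N$. Since $\Xi_\chi$ is supported in $(1,2)$, Mellin inversion bounds the contribution of one range by a constant times
\begin{equation}\label{eq:mellin}
\sum_\chi\int_\R|\widetilde\Xi_\chi(\theta)\,\mathcal M(\chi,\theta)\,\mathcal N(\chi,\theta)|\,d\theta,
\end{equation}
where $\mathcal M=X^{-1}\sum_a\mu(a)\chi(a)a^{i\theta}$ and $\mathcal N=Y^{-1}\sum_b\beta_b\chi(b)b^{i\theta}$.

Let $\mathcal S=\bigcup_j[\theta_j-R^5,\theta_j+R^5]$, a set of measure at most $2R^6$. Integration by parts gives $\widetilde\Xi_\chi(\theta)\ll R\sum_j(1+|\theta-\theta_j|)^{-2}$. So the complement of $\mathcal S$ contributes $O(L/R)$ to \eqref{eq:mellin}.

On $\mathcal S$ we use the Hal\'asz--Montgomery method \cite{Mo1}. By Lemma \ref{lem:vdc}, for $\theta,\theta'\in\mathcal S$,
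$$
\frac1X\sum_{X<a\leq2X}\chi(a)\overline{\chi'(a)}a^{i(\theta-\theta')}\ll\frac{1_{\chi=\chi'}}{1+|\theta-\theta'|}+U^{-c_0},
$$
and likewise with $Y$ in place of $X$. Summed over $\chi'$ and integrated over $\theta'\in\mathcal S$, the right side is $O(L+R^8U^{-c_0})=O(L)$. By Schur's test and duality,
\begin{equation}\label{eq:HM}
\sum_\chi\int_{\mathcal S}|\mathcal M|^2\,d\theta\ll L,\qquad\sum_\chi\int_{\mathcal S}|\mathcal N|^2\,d\theta\ll L^3 .
\end{equation}

Fix a large $B$. By Lemma \ref{lem:coef} and \eqref{eq:HM}, the characters with $q_\chi>L^B$ contribute $O(L^{C_1+6-\gamma B})$ on $\mathcal S$. There are at most $L^{2B}$ other characters. For each of them, $\sup_{\mathcal S}|\mathcal M|$ is negligible by Lemma \ref{lem:VK}, and $\int|\widetilde\Xi_\chi|^2\ll1$ by Plancherel's theorem. By the Cauchy--Schwarz inequality and \eqref{eq:HM}, their contribution is negligible. As $B$ is arbitrary, the lemma follows.
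\end{proof}

\subsection{Proof of Proposition \ref{prop:II}}

We write
$$
\langle\Lambda^\II,F\rangle=\langle\Lambda^\II,F-F^\sharp\rangle+\langle\Lambda^\II,F^\natural\rangle+\langle\Lambda,F^\sharp-F^\natural\rangle-\langle\Lambda^\I,F^\sharp-F^\natural\rangle .
$$
The first term is negligible by \eqref{eq:sharp}, and the second by Lemma \ref{lem:natural}. Only proper prime powers contribute to the third, which is therefore $O(R^2N^{-1/2})$.

For the fourth term we use \eqref{eq:typeI}. If $\chi\neq1$, then $\chi(m)1_{v\mid m}$ has mean zero for every $v$. If $q>R$, then $\E(c_qG_j)=0$ for every $j$. Hence, by \eqref{eq:yq},
\begin{align*}
\langle\Lambda^\I,F^\natural\rangle&=\int_1^2y_1(t)\Xi_1(t)\,dt+O(1/R),\\
\langle\Lambda^\I,F^\sharp\rangle&=\int_1^2\sum_{q\leq R}y_q(t)\,\E\big(c_q\,\Xi(t,\cdot)\big)\,dt+O(1/R).
\end{align*}
Replace $y_q(t)$ by $\mu(q)/\varphi(q)$ in both lines. The $c_q$ are orthogonal, $\E c_q^2=\varphi(q)$ and $|\Xi|\leq1$. So by Lemma \ref{lem:yq} and the Cauchy--Schwarz inequality, the error is $\ll_AL^{-A}(\sum_{q\leq R}\tau(q)^2/q)^{1/2}$, which is negligible. By \eqref{eq:repr} with $\chi=1$, both integrals have now become $\int_1^2\Xi_1(t)\,dt$. So the fourth term is negligible too. \qed

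\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
We may assume that $f$ is a character. Let $w\leq L^A$ and $B=(A+2)/\gamma$. By Proposition \ref{prop:II} and \eqref{eq:yq},
$$
\langle\Lambda,F\rangle=\sum_{q\leq U^2}\big\langle y_q(m/N)c_q,F\big\rangle+O(L^{-A}).
$$
Split the range $q>L^B$ dyadically and apply Proposition \ref{prop:words}(a) to $F(m)$ and to $F(m)\log(m/N)$. This range contributes $O(L^{2-\gamma B})=O(L^{-A})$. For $q\leq L^B$, Lemma \ref{lem:yq} lets us replace $y_q$ by $\mu(q)/\varphi(q)$ with a negligible error. Since $q/\varphi(q)\ll q^{\gamma/2}$, Proposition \ref{prop:words}(a) then bounds the contribution of $w<q\leq L^B$ by $O(w^{-\gamma/2})$. Thus
$$
\langle\Lambda-\Lambda_w,F\rangle\ll_Aw^{-\gamma/2}.
$$
Apply this with $A+1$ in place of $A$, and with $N$ replaced by each $N/2^j\geq\sqrt N$, $j\geq1$. The remaining integers and the proper prime powers contribute $O(w\sqrt N)$ to the unnormalized sum. The theorem follows with $c(d)=\gamma/2$.
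\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We recall why every power $T^Q$, $Q\geq1$, is uniquely ergodic. The unique $T$-invariant measure is Haar measure. If it were not ergodic for $T^Q$, then $T$ would have an eigenvalue $\zeta\neq1$ with $\zeta^Q=1$. Expanding in $y$, we could take an eigenfunction of the form $\phi(x)e(\xi'\cdot y)$. Its $Q$th power is invariant, hence constant, so $\xi'=0$. Thus $\zeta=e(h\cdot\alpha)$ for some $h\neq0$, and $e(Qh\cdot x)$ is a non-constant invariant function. This is a contradiction. Now let $\nu$ be any $T^Q$-invariant probability measure. Then $Q^{-1}\sum_{0\leq j<Q}T^j_*\nu$ is Haar measure. So $\nu$ is absolutely continuous, and by ergodicity it is Haar measure.

Let $f$ be a non-trivial character and fix $w$. The function $\Lambda_w$ has some period $Q$. Splitting into classes modulo $Q$, we see that $N^{-1}\sum_{m\leq N}\Lambda_w(m)f(T^mz)\to0$ uniformly in $z$. By Theorem \ref{thm:quant} with $A=1$,
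$$
\limsup_{N\to\infty}\ \sup_z\Big|\frac1N\sum_{p\leq N}f(T^pz)\log p\Big|\ll w^{-c(d)} .
$$
Let $w\to\infty$. The case $f=1$ is the prime number theorem, and the case of continuous $f$ follows by uniform approximation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $q_n$ be the denominators of the convergents of $\alpha$. We first recall that $T^{q_n}$ tends uniformly to the identity. For $h\neq0$,
$$
\Big|\sum_{0\leq j<q_n}e(jh\alpha)\Big|=\frac{|\sin\pi hq_n\alpha|}{|\sin\pi h\alpha|}\leq|h| .
$$
This is trivial for $|h|\geq q_n$, and follows from $\|h\alpha\|\geq\|q_n\alpha\|$ otherwise. The left side tends to $0$ for each fixed $h$. Since $\widehat g(0)=0$ and $\sum|h\widehat g(h)|<\infty$, dominated convergence gives the claim.

Let $f$ be a character, let $\beta$ be a rational number that is not an integer, and put $\Sigma_N(z)=N^{-1}\sum_{m\leq N}e(\beta m)f(T^mz)$. Shifting $m$ by $q_n$ gives
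$$
|1-e(\beta q_n)|\,|\Sigma_N(z)|\leq\sup|f\circ T^{q_n}-f|+2q_n/N .
$$
Consecutive denominators are coprime, so $|1-e(\beta q_n)|\gg_\beta1$ for infinitely many $n$. Hence $\Sigma_N\to0$ uniformly. The function $\Lambda_w-1$ is a finite linear combination of such exponentials $e(\beta m)$. The first assertion now follows from Theorem \ref{thm:quant}, on letting $N\to\infty$, then $w\to\infty$, and approximating a continuous $f$ uniformly.

For the second assertion, one direction is Theorem \ref{thm:main}. Conversely, suppose that $T$ is minimal and satisfies a prime number theorem. By the first assertion, the Birkhoff averages of every continuous $f$ converge everywhere. We finish with a classical argument (see \cite{Ox}). The limit is $T$-invariant and, as a pointwise limit of continuous functions, has a point of continuity. Every orbit accumulates at that point, so the limit is constant. Therefore all invariant probability measures give $f$ the same integral, and $T$ is uniquely ergodic.
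\end{proof}

\end{document}
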